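\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\def\C{\mathbb{C}}\def\Q{\mathbb{Q}}\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}\def\FF{\mathbb{F}}
\def\CH{\operatorname{CH}}\def\ev{\operatorname{ev}}\def\tr{\mathrm{tr}}
\def\holo{\mathrm{holo}}\def\bI{\mathbf{I}}
\def\sO{\mathscr{O}}\def\sA{\mathscr{A}}\def\sX{\mathscr{X}}
\def\sS{\mathscr{S}}\def\sG{\mathscr{G}}\def\sB{\mathscr{B}}
\def\a{\alpha}\def\b{\beta}\def\e{\varepsilon}\def\o{\omega}\def\s{\sigma}
\def\ot{\otimes}
\def\F#1#2#3#4#5{\,{}_3F_2\left({{#1,#2,#3}\atop{#4,#5}};1\right)}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\begin{document}
\title{On the irrationality of the harmonic volume of Fermat curves}
\author{Claude}
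\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for all but $O(X^\e)$ degrees $N\le X$, the complex Abel-Jacobi images of the Ceresa cycles $W_k-W_k^-$, $1\le k\le g-2$, of the Fermat curve of degree $N$ have infinite order in the transcendental part of the intermediate Jacobian. The same holds for almost all cyclic Fermat quotients of prime degree. We also show that Otsubo's hypergeometric irrationality condition holds for a positive proportion of all $N$. The proofs apply a transcendence method to the contiguity relations of ${}_3F_2(1)$.
\end{abstract}
\maketitle

\section{Introduction}

Let $C$ be a smooth projective complex curve of genus $g$, with Jacobian $J$. The target of the Abel-Jacobi map
$$\Phi_k\colon \CH_k(J)_{\hom}\to J_k(J)=H_{2k+1}(J,\R)/H_{2k+1}(J,\Z)$$
contains the abelian variety attached to the largest sub-Hodge structure of level at most one. We write $J_k^\tr$ for the quotient by this abelian variety, and $\Phi_k^\tr$ for the induced map. It kills the algebraically trivial cycles. Let $W_k\subset J$ be the image of $C^k$, and put
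$$\nu_k(C)=\Phi_k^\tr(W_k-W_k^-)\in J_k^\tr .$$
This element is independent of the base point. It is the Hodge-theoretic obstruction to the algebraic triviality of Ceresa's cycle \cite{ceresa}.

Harris \cite{harris1} expressed $\Phi_1(W_1-W_1^-)$ through iterated integrals, which he called the harmonic volume. For the Fermat curve $F_N$ of degree $N=4$, he showed numerically that it obstructs algebraic triviality \cite{harris2}. Extending work of Tadokoro, Otsubo \cite{otsubo} treated all $N$. The relevant numbers are the values of
\begin{equation}\label{defV}
V(\a_1,\b_1,\a_2,\b_2)=
\frac{\int_{0<u<v<1}u^{\a_1-1}(1-u)^{\b_1-1}v^{\a_2-1}(1-v)^{\b_2-1}\,du\,dv}{B(\a_1,\b_1)B(\a_2,\b_2)}
\end{equation}
at points with denominator $N$. Each is a product of gamma values and a value ${}_3F_2(1)$. Otsubo proved that $W_k-W_k^-$ has infinite order modulo algebraic equivalence if a suitable such number lies outside $\Q(\mu_N)$; see \cite{tadokoro} for quotients of $F_N$. No numerical computation can confirm a condition of this kind. As far as we know, it has not been established for any $N$.

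The known results on infinite order go around this question. Bloch \cite{bloch} and Kimura \cite{kimura} treated $F_4$ and the Klein quartic modulo algebraic equivalence by $\ell$-adic methods. Eskandari and Murty \cite{em1} showed that $\Phi_1(W_1-W_1^-)$ has infinite order for $F_N$ if $N$ has a prime factor $p>7$. They conjectured the same for the non-hyperelliptic cyclic quotients of $F_p$ \cite{em2}, and Nemoto \cite{nemoto} proved this for the quotients with an extra automorphism of order three. These last two proofs detect the class by a point of the Jacobian, so they give no information on $\nu_k$. The recent criterion of Shnidman and Sweeting \cite{ss} needs a reduction whose dual graph contains a cycle, which a curve with CM Jacobian does not have.

In this paper, we settle the question for almost all $N$. Let $C_N^{a,b}$ be the smooth projective model of $y^N=x^a(1-x)^b$. We call a curve $C$ \emph{non-torsion} if $g\ge3$ and $\nu_k(C)$ has infinite order for all $1\le k\le g-2$. In that case the cycles $W_k-W_k^-$ have infinite order modulo algebraic equivalence.

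\begin{theorem}\label{main}
Let $\e>0$. The implied constants below depend only on $\e$.
\begin{enumerate}
\item The Fermat curve $F_N$ is non-torsion for all but $O(X^\e)$ integers $N\le X$.
\item Let $a>b\ge1$ be coprime. Then $C_N^{a,b}$ is non-torsion for all but $O(a^2b^{-1}X^\e)$ integers $N\le X$.
\item Among the $\asymp X^2/\log X$ pairs $(p,s)$ with $p\le X$ prime and $1\le s\le p-2$, all but $O(X^{3/2+\e})$ give a non-torsion curve $C_p^{1,s}$.
\end{enumerate}
\end{theorem}

Exceptions do occur in (ii): the curves $C_9^{2,1}$, $C_{12}^{3,1}$ and $C_{15}^{5,1}$ have torsion Abel-Jacobi image \cite{beauville,ls}. Part (iii) proves a strong form of the conjecture of Eskandari and Murty for almost all quotients. On the hypergeometric values themselves, we prove:

\begin{theorem}\label{values}\
\begin{enumerate}
\item The integers $N$ such that
$$\frac{\Gamma(1-\frac hN)^4}{\Gamma(1-\frac{2h}N)^2}\F{\frac hN}{\frac hN}{1-\frac{2h}N}{1}{1}\notin\Q(\mu_N)$$
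for some $h$ with $0<h<N/2$, $(h,N)=1$, have positive lower density.
\item Let $\eta,\e>0$. For all but $O_{\eta,\e}(X^{3/4+\e})$ primes $N\le X$, the proportion of points $\a\in\{\frac1N,\dots,\frac{N-1}N\}^4$ with $V(\a)\in\Q(\mu_N)$ is less than $\eta$.
\end{enumerate}
\end{theorem}

The condition in (i) is exactly the hypothesis of \cite[Theorem 1.1 (i)]{otsubo}. Our proofs bound the number of exceptions. They do not decide any single $N$, and in particular they say nothing about Harris' case $N=4$.

The method is as follows. We let the parameters vary. For $A\in\Z_{>0}^4$, the function $V(zA)$ satisfies a first order difference equation whose inhomogeneous term is a product of gamma functions. If many $N$ were exceptional, these functions would take algebraic values at many rational points. There are three obstacles to a contradiction: the heights of these values are unknown, their degrees can be as large as $N$, and the shift $z\mapsto z+1$ introduces gamma values, which need not be algebraic.

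The difference equation controls the heights along each progression $x+\Z_{\ge0}$, so the initial heights do not matter. The gamma values can be treated as unknowns, because there are many more iterated integrals than gamma factors: the former are indexed by pairs of differential forms, and the latter by single forms. Finally, our bound for the number of points (Theorem \ref{dioph}) is almost linear in the degree. This is essential, since an exceptional $N$ supplies only about $\varphi(N)$ points, each of degree up to $\varphi(N)$.

The auxiliary function is built as in Schneider's method, and the determinant is the difference analogue of that of Siegel and Shidlovskii; see \cite{lang} for both, and \cite{bb} for determinants with several vanishing solutions. Fischler \cite{fischler} combined Siegel's lemma with such a determinant in his work on zeta values. Our choice of a subspace of least slope is modelled on the obstructing subgroups of \cite{pw}. Strong independence results for gamma values and mixed Tate periods have been announced recently (see \cite{joint} and its references). We use none of them.

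In \S2, we relate $\nu_k$ to the function $V$. In \S3, we prove the theorem on difference equations, and in \S4 we apply it to $V$. Theorems \ref{main} and \ref{values} are proved in \S5.

\section{Abel-Jacobi maps and harmonic volume}

In this section, we put the results of Harris, Pulte and Otsubo in the form that we need.

\subsection{Reduction to $k=1$}
Let $M_k\subset H_{2k+1}(J,\Q)(-k)$ be the largest sub-Hodge structure of type $(0,-1)+(-1,0)$. An element of $J_k^\tr$ is torsion if and only if its lifts to $H_{2k+1}(J,\R)$ lie in $H_{2k+1}(J,\Q)+M_k\ot\R$.

\begin{lemma}\label{reduction}
If $\nu_1(C)$ has infinite order, then $C$ is non-torsion.
\end{lemma}

\begin{proof}
We have $g\ge3$, since otherwise $J_1^\tr=0$. By \cite[Lemma 3.5]{otsubo}, the element $k!\,\Phi_k(W_k-W_k^-)$ is the image of $\Phi_1(W_1-W_1^-)$ under the Pontryagin product with $k[W_1]^{*(k-1)}$. As $[W_1]\in\wedge^2H_1(J,\Q)$ is non-degenerate, this product is an injection $\wedge^3H_1\to\wedge^{2k+1}H_1$ for $k\le g-2$. Polarizable rational Hodge structures are semisimple, so it has a left inverse which is a morphism of Hodge structures. This inverse maps $M_k$ into $M_1$, and the lemma follows.
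\end{proof}

We regard $J_1(J)$ as $\operatorname{Hom}(\wedge^3H^1(C,\Z),\R/\Z)$. Let $\xi=\sum\phi_i\ot\phi_i'$ be in the kernel of the cup product $H^1(C)^{\ot2}\to H^2(C)$, with harmonic forms $\phi_i,\phi_i'$. There is a unique $1$-form $\eta_\xi$, orthogonal to the closed forms, with $d\eta_\xi+\sum\phi_i\wedge\phi_i'=0$. Suppose that $\xi$ is integral, and that a loop $\gamma$ at the base point is Poincar\'e dual to $\psi\in H^1(C,\Z)$. The theorem of Harris \cite{harris1} and Pulte \cite{pulte} (see \cite[Theorems 2.1 and 2.2]{otsubo}) states that
\begin{equation}\label{HP}
\Phi_1(W_1-W_1^-)\Bigl(\sum\phi_i\wedge\phi_i'\wedge\psi\Bigr)\equiv2\int_\gamma\Bigl(\sum\phi_i\phi_i'+\eta_\xi\Bigr)\pmod\Z,
\end{equation}
where $\int_\gamma\phi\phi'$ is the iterated integral.

\subsection{Fermat curve}
Let $F_N$ have affine equation $x^N+y^N=1$ and base point $(0,1)$. Put $K=\Q(\mu_N)\subset\C$, and let $G=\mu_N^2$ act on the coordinates. Let $\bI$ be the set of $(a,b)\in(\Z/N\Z)^2$ with $a,b,a+b\ne0$. Write $\langle a\rangle\in\{1,\dots,N-1\}$ for the representative of $a$, and let $\delta$ be the path $t\mapsto(t^{1/N},(1-t)^{1/N})$, $0\le t\le1$.

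For $(a,b)\in\bI$, let $\o^{a,b}$ be the multiple of $x^{\langle a\rangle-1}y^{\langle b\rangle-N}dx$ with $\int_\delta\o^{a,b}=1$. These forms are of the second kind and are regular on the affine curve. They give a basis of $H^1(F_N,\C)$, and $G$ acts on $\o^{a,b}$ by the character $(\zeta,\zeta')\mapsto\zeta^a\zeta'^b$. The holomorphic ones are indexed by $\bI_\holo=\{(a,b)\in\bI\mid\langle a\rangle+\langle b\rangle<N\}$, which contains exactly one of $\pm(a,b)$. For these facts, see \cite[\S4.1]{otsubo}.

The complement of the graph $G\delta$ is a union of discs, so every loop can be deformed into this graph. Hence $\o^{a,b}\in H^1(F_N,K)$, and its Galois conjugates are the classes $\o^{ha,hb}$ with $h\in(\Z/N\Z)^*$. The following is a variant of \cite[Proposition 4.5 and Corollary 4.7]{otsubo}.

\begin{proposition}\label{criterion}
Let $(a_i,b_i)\in\bI$ $(i=1,2,3)$ have sum zero, and suppose that $(h_0a_i,h_0b_i)\in\bI_\holo$ for $i=1,2,3$ and some unit $h_0$. Let $C$ be the quotient of $F_N$ by a subgroup of $G$ fixing the three forms $\o^{a_i,b_i}$. If $\nu_1(C)$ is torsion, then
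$$V\Bigl(\frac{\langle ha_1\rangle}N,\frac{\langle hb_1\rangle}N,\frac{\langle ha_2\rangle}N,\frac{\langle hb_2\rangle}N\Bigr)\in K$$
for every unit $h$ such that $(ha_1,hb_1),(ha_2,hb_2)\in\bI_\holo$.
\end{proposition}

\begin{proof}
The classes $\Omega_h=\o^{ha_1,hb_1}\wedge\o^{ha_2,hb_2}\wedge\o^{ha_3,hb_3}$ come from the Jacobian of $C$ and are Galois conjugate. Since $\Omega_{h_0}$ has type $(3,0)$, it vanishes on $M_1$. As $M_1$ is rational, every $\Omega_h$ vanishes on $M_1$. The Ceresa cycle of $F_N$ pushes forward to a multiple of that of $C$. So if $\tilde\Phi$ is a real lift of $\Phi_1(W_1-W_1^-)$ for $F_N$, then $\tilde\Phi(\Omega_h)\in K$.

Fix $h$ as in the statement. Put $\o_i=\o^{ha_i,hb_i}$ and $\o'=\o^{-ha_3,-hb_3}$. The number in question is $v=\int_\delta\o_1\o_2$. The group $G$ acts on $\o_1\ot\o_2$ and on $\o'$ by the same character, so $\int_\gamma\o_1\o_2=v\int_\gamma\o'$ for every translate $\gamma$ of $\delta$. Modulo products of ordinary integrals, an iterated integral of length two is additive under composition of paths and changes sign under reversal. The integrals of $\o_1,\o_2$ over the edges lie in $K$. Hence
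$$\int_\gamma\o_1\o_2\equiv v\int_\gamma\o'\pmod K$$
for every loop $\gamma$ in the graph.

As $\o_1\wedge\o_2=0$ on $F_N$, we have $\eta_\xi=0$ for $\xi=\o_1\ot\o_2$. Extending \eqref{HP} linearly over $K$, we obtain
$$\tilde\Phi(\Omega_h)\equiv\pm2\langle\o',\o_3\rangle\,v\pmod K.$$
The cup product $\langle\o',\o_3\rangle$ lies in $K$, and it is non-zero by Poincar\'e duality. Thus $v\in K$.
\end{proof}

\section{Difference equations}

In this section, we bound the number of rational points at which several sums of hypergeometric terms are simultaneously algebraic.

\subsection{Statement}
Let $\theta_1,\dots,\theta_t$ and $V_1,\dots,V_m$ be holomorphic functions on $\operatorname{Re}z>0$, the $\theta_j$ without zeros. Let $w_1,\dots,w_m\in\{-4,\dots,4\}^t$ be distinct, and put $R_i=\theta^{w_i}$ in multi-index notation. Suppose that
$$\theta_j(z+1)=r_j(z)\theta_j(z),\qquad V_i(z+1)=V_i(z)+\rho_i(z)R_i(z)$$
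with $r_j,\rho_i\in\Q(z)$. Then $r_j^{\pm1}$ and $\rho_i$ lie in the ring $\sO\subset\Q(z)$ of functions with no pole on $(0,\infty)$.

\begin{assumption}\label{ass}\
\begin{enumerate}
\item If $0\ne w\in\Z^t$, then $r^w$ is not of the form $f(z+1)/f(z)$ with $f\in\Q(z)^*$.
\item No function $V_i-fR_i$ with $f\in\Q(z)$ has period $1$.
\end{enumerate}
\end{assumption}

We say that a sequence $(c_n)_{n\ge0}$ of rational numbers, or of rational vectors, has \emph{type} $\tau$ if $c_0,\dots,c_n$ have size $O(e^{\tau n})$ and a common denominator $O(e^{\tau n})$.

\begin{theorem}\label{dioph}
Suppose that Assumption \ref{ass} holds and $m>2t$. Let $\tau,d\ge1$ and $X\ge3$, and suppose that the $R_i$ and $V_i$ are $O(e^{\tau|z|})$ on $\operatorname{Re}z\ge1$. Let $\sX\subset(0,1]$ be a set of rational numbers with denominators at most $X$, such that for each $x\in\sX$:
\begin{enumerate}
\item[(a)] there is a number field $K_x\subset\C$ of degree at most $d$ with $V_i(x)\in K_x+\Q R_i(x)$ for all $i$;
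\item[(b)] the sequence of vectors $\Bigl(\dfrac{R_i(x+n)}{R_i(x)},\dfrac{V_i(x+n)-V_i(x)}{R_i(x)}\Bigr)_{1\le i\le m}$ has type $\tau$.
\end{enumerate}
Then
$$|\sX|\le c(m,t)\,\tau d\,(d^2\log X)^{(2t+1)/(m-2t)},$$
where $c(m,t)$ depends only on $m$ and $t$.
\end{theorem}

The constants implied in the hypotheses do not enter the conclusion.

\subsection{Stable subspaces}
Let $\sA=\Q[Y_1,\dots,Y_m,T_1^{\pm1},\dots,T_t^{\pm1}]$. We grade it by $\Z^t$, giving $\Q[Y]T^w$ the weight $w$. The derivations $\nabla_i=T^{w_i}\partial/\partial Y_i$ commute and are locally nilpotent. Define an automorphism $\s$ of $\Q(z)\ot\sA$ by
$$\s z=z+1,\qquad\s T_j=r_jT_j,\qquad\s Y_i=Y_i+\rho_iT^{w_i}.$$
For $y\in\sA$ of weight $w$, Taylor's formula gives
\begin{equation}\label{sigma}
\s y=r^w\exp\Bigl(\sum\rho_i\nabla_i\Bigr)y .
\end{equation}
We call a finite-dimensional subspace $E\subset\sA$ \emph{admissible} if it is graded and stable under all the $\nabla_i$. We then write $E=\bigoplus_wE_wT^w$ with $E_w\subset\Q[Y]$. By \eqref{sigma}, $\s$ maps $\sO\ot E$ into itself.

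The next lemma amounts to computing a difference Galois group \cite{ps}. We give a direct proof.

\begin{lemma}\label{stable}
Let $E$ be admissible. Every $\s$-stable $\Q(z)$-subspace $S\subset\Q(z)\ot E$ equals $\Q(z)\ot E'$ for an admissible $E'\subset E$.
\end{lemma}

\begin{proof}
Put $M=\wedge^{\dim S}E$. It is graded, the $\nabla_i$ act on it as derivations, and \eqref{sigma} holds for its homogeneous elements. Let $P\in\Q(z)\ot M$ span the $\s$-stable line $\wedge^{\dim S}S$. It suffices to show that this line contains a non-zero homogeneous $y\in M$ killed by all the $\nabla_i$. Indeed, we can then take $E'=\{y'\in E\mid y'\wedge y=0\}$.

Put $M^0=0$ and $M^j=\{y\in M\mid\nabla_iy\in M^{j-1}\text{ for all }i\}$. These graded subspaces exhaust $M$. Let $j$ be minimal with $P\in\Q(z)\ot M^j$. An element of $M^j/M^{j-1}$ of weight $w$ is multiplied by $r^w$ under $\s$. Let $f,f'$ be non-zero coordinates of $P$ in a homogeneous basis of this quotient, belonging to weights $w,w'$. Then $r^w\s f/f=r^{w'}\s f'/f'$. By Assumption \ref{ass} (i), we get $w=w'$, and then $f/f'$ is constant. After rescaling, therefore,
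$$P=y+P',\qquad\s P=r^wP,$$
with $y\in M^j\setminus M^{j-1}$ of weight $w$ and $P'\in\Q(z)\ot M^{j-1}$. If $j=1$, we are done.

If $j\ge2$, choose $i$ with $\nabla_iy\notin M^{j-2}$. Take a linear form $\ell$ on $M^{j-1}/M^{j-2}$, supported in weight $w+w_i$, with $\ell(\nabla_iy)=1$. Modulo $M^{j-2}$, we have
$$r^w\sum_{i'}\rho_{i'}\nabla_{i'}y+\s P'\equiv r^wP'.$$
Apply $\ell$ and put $f=-\ell(P')$. Since the $w_{i'}$ are distinct, we obtain $\rho_i=r^{w_i}\s f-f$. So $V_i-fR_i$ has period $1$, contrary to Assumption \ref{ass} (ii).
\end{proof}

\subsection{Proof of Theorem \ref{dioph}}
We may assume $\sX\ne\emptyset$.

\medskip\noindent\emph{Step 1: specialization.}
For $x\in\sX$ and $n\ge0$, hypothesis (a) and the difference equations allow us to write
$$V_i(x+n)=v_{x,i}+u_{x,n,i}R_i(x),\qquad v_{x,i}\in K_x,\quad u_{x,n,i}\in\Q,$$
with $v_x=(v_{x,i})_i$ independent of $n$. Define a ring homomorphism $\ev_{x,n}\colon\sO\ot\sA\to K_x[T^{\pm1}]$ by
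$$z\mapsto x+n,\qquad T_j\mapsto\frac{\theta_j(x+n)}{\theta_j(x)}T_j,\qquad Y_i\mapsto v_{x,i}+u_{x,n,i}T^{w_i}.$$
Then $\ev_{x,n}\circ\s=\ev_{x,n+1}$. Substituting $T=\theta(x)$ in $\ev_{x,n}(P)$ gives the value at $x+n$ of the function $P(z,V(z),\theta(z))$.

On elements of $\sA$ of a given weight, $\ev_{x,n}$ is a non-zero rational multiple of $\exp(\sum_iu_{x,n,i}\nabla_i)$ followed by the substitution $Y=v_x$. So for admissible $E$ we have
\begin{equation}\label{image}
\ev_{x,n}(E)=\bigoplus_wE_w(v_x)T^w,
\end{equation}
where $E_w(v_x)\subset K_x$ is the space of values at $v_x$. Let $n_x(E)$ be the dimension of \eqref{image} over $\Q$; it is independent of $n$. If $E\ne0$, then $E$ contains some $T^w$, as we see by applying the $\nabla_i$ repeatedly. Hence the \emph{slope}
$$s(E)=\frac1{\dim E}\sum_{x\in\sX}n_x(E)$$
is positive.

Let $L\ge1$ be an integer, to be chosen at the end. The products of at most $L$ of the elements $Y_i$, $T^{w_i}$ span an admissible space $\sA_L$. Its dimension is at least $L^m/m!$, and it has at most $\Lambda=(9L)^t$ weights. Only finitely many slopes occur among its non-zero admissible subspaces. Fix one such subspace $E$ of least slope, and put $s=s(E)$ and $\kappa=\dim E$. Then
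\begin{equation}\label{slope}
s\le s(\sA_L)\le|\sX|\,d\Lambda\,m!\,L^{-m}.
\end{equation}

\medskip\noindent\emph{Step 2: the auxiliary function.}
Let $D$ be an integer which tends to infinity while all the preceding data stay fixed. Put
$$n_0=\lfloor D/(2s)\rfloor,\qquad n_1=\lceil2\Lambda D/s\rceil,\qquad H=\tau Ln_1+D\log X.$$
Below, $c_1,c_2,\dots$ are absolute constants, and the estimates hold for large $D$. Any fixed factor is absorbed in $e^H$.

Write $(z)_l=z(z+1)\cdots(z+l-1)$. We have $|(z)_l/l!|\le2^{|z|+l}$. If $z$ is rational with denominator $N$, then $N^{2l}(z)_l/l!\in\Z$. Fix a basis $y_1,\dots,y_\kappa$ of $E$, and consider
$$P=\sum_{0\le l<D}\sum_{j=1}^\kappa p_{l,j}\frac{(z)_l}{l!}\,y_j,\qquad p_{l,j}\in\Z .$$
Fix also a $\Q$-basis of \eqref{image} for each $x$. For $n\le9n_1$, the coordinates of $\ev_{x,n}(P)$ are rational linear forms in the $p_{l,j}$. By (b), for each $x$ their coefficients have size and common denominator at most $e^{c_1H}$.

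The conditions
$$\ev_{x,n}(P)=0\qquad(x\in\sX,\ 7n_1\le n<7n_1+n_0)$$
are $n_0s\kappa\le D\kappa/2$ linear equations in $D\kappa$ unknowns. By Siegel's lemma, they have a solution $P\ne0$ with $|p_{l,j}|\le e^{c_2H}$.

The function $F(z)=P(z,V(z),\theta(z))$ is bounded by $e^{c_3H}$ on the disc $|z-8n_1|\le7n_1$. It has $|\sX|n_0$ distinct zeros $\zeta$ in $[7n_1,9n_1]$. The maximum principle applied to $F(z)/\prod(z-\zeta)$ gives
\begin{equation}\label{small}
|F(z)|\le3^{-|\sX|n_0}e^{c_3H}\qquad(7n_1\le z\le9n_1).
\end{equation}

\medskip\noindent\emph{Step 3: Liouville's inequality.}
Let $x\in\sX$ and $7n_1\le n<8n_1$. Put $Q_l=\ev_{x,n}(\s^lP)=\ev_{x,n+l}(P)$ for $0\le l<\kappa$. These are $K_x$-linear combinations of a fixed set of at most $\Lambda$ monomials $T^w$. After multiplication by a positive integer at most $e^{c_4H}$, their coefficients become algebraic integers with all conjugates at most $e^{c_4H}$.

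Suppose that some $T^w$ lies in the $K_x$-span of the $Q_l$. Choose a basis of this span among the $Q_l$. By Cramer's rule, the coordinates of $T^w$ are quotients of minors of order at most $\Lambda$. A non-zero algebraic integer has norm at least $1$ in absolute value, so these coordinates are at most $e^{c_5d\Lambda H}$. Substituting $T=\theta(x)$ and using \eqref{small}, we find
$$|\theta(x)^w|\le3^{-|\sX|n_0}e^{c_6d\Lambda H}.$$
The left side takes only finitely many values, all non-zero. Consequently, if $D$ is large and
\begin{equation}\label{contra}
|\sX|n_0\ge c_6d\Lambda H,
\end{equation}
then for all such $x$ and $n$, the $K_x$-span of the $Q_l$ contains no monomial $T^w$.

\medskip\noindent\emph{Step 4: the determinant.}
We show that \eqref{contra} fails for large $D$. Suppose that it holds. By Lemma \ref{stable}, the $\Q(z)$-span of all the $\s^lP$, $l\ge0$, is $\Q(z)\ot E'$ with $0\ne E'\subset E$ admissible. If $\kappa'=\dim E'$, then $P,\s P,\dots,\s^{\kappa'-1}P$ is a basis of this span.

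There is a polynomial $q$, independent of $D$ and without positive zeros, such that the $q\s^lP$ $(l<\kappa)$ lie in $\Q[z]\ot E$ and have degree at most $D+O(1)$. Consider the square matrix of coordinates of the $q\s^lP$ $(l<\kappa')$ in a $\Q$-basis of $E'$. Its determinant $\Delta$ is a non-zero polynomial, and
$$\deg\Delta\le\kappa'(D+O(1)).$$

Take $x$ and $n$ as in Step 3. At $z=x+n$, the rows of the matrix span a subspace of $E'$. Its image under $\ev_{x,n}$ is the $\Q$-span of $Q_0,\dots,Q_{\kappa'-1}$. By Step 3, this span meets each summand $E'_w(v_x)T^w$ of $\ev_{x,n}(E')$ only in $0$. So the corank of the matrix at $x+n$ is at least
$$\max_w\dim_\Q E'_w(v_x)\ge n_x(E')/\Lambda,$$
and $\Delta$ vanishes there to at least this order. The points $x+n$ are distinct. By the minimality of $s$, we get
$$\deg\Delta\ge\frac{n_1}\Lambda\sum_xn_x(E')\ge\frac{n_1s\kappa'}\Lambda\ge2\kappa'D .$$
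This is a contradiction for large $D$.

\medskip\noindent\emph{Step 5: conclusion.}
Thus $|\sX|n_0<c_6d\Lambda H$ for all large $D$. Dividing by $D$ and passing to the limit gives
$$|\sX|\le4c_6\tau d\Lambda^2L+2c_6\,s\,d\Lambda\log X .$$
Let $L$ be the least positive integer with $L^{m-2t}\ge4c_6m!\,81^td^2\log X$. By \eqref{slope}, the second term is at most $|\sX|/2$. Hence $|\sX|\le8c_681^t\tau dL^{2t+1}$, which proves the theorem. \qed

\section{Generalized hypergeometric functions}

In this section, we verify the hypotheses of Theorem \ref{dioph} for the restrictions of $V$ to lines through the origin.

\subsection{Contiguity relations}
For $\a=(\a_1,\b_1,\a_2,\b_2)$, the \emph{four sums} of $\a$ are
$$\a_1+\b_1,\quad\a_2+\b_2,\quad\a_1+\a_2,\quad\b_1+\b_2 .$$
We write $|\a|$ for the sum of all four coordinates, and put
$$R(\a)=\frac{B(\a_1+\a_2,\b_1+\b_2)}{B(\a_1,\b_1)B(\a_2,\b_2)}.$$
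Thus $R$ is the product of the gamma values of the four sums, divided by those of the four coordinates and of $|\a|$. Let $\Omega\subset\C^4$ be the domain where none of the four sums lies in $\Z_{\le0}$. It is stable under adding the standard basis vectors $e_1,\dots,e_4$.

For positive real $\a$, the number $V(\a)$ is the probability that a beta variable with parameters $(\a_1,\b_1)$ is less than an independent one with parameters $(\a_2,\b_2)$. In particular,
\begin{equation}\label{swap}
0<V(\a)<1,\qquad V(\a_1,\b_1,\a_2,\b_2)+V(\a_2,\b_2,\a_1,\b_1)=1 .
\end{equation}
The recurrences below are known in statistics \cite{cook}.

\begin{lemma}\label{contig}
The function $V$ extends holomorphically to $\Omega$, and
\begin{align*}
V(\a+e_1)-V(\a)&=-R(\a)/\a_1,&V(\a+e_2)-V(\a)&=R(\a)/\b_1,\\
V(\a+e_3)-V(\a)&=R(\a)/\a_2,&V(\a+e_4)-V(\a)&=-R(\a)/\b_2 .
\end{align*}
On $\Omega$, we have $(V,R)=(1,0)$ if $\a_1\in\Z_{\le0}$, and $(V,R)=(0,0)$ if $\a_2\in\Z_{\le0}$.
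\end{lemma}

\begin{proof}
Put $I_v(a,b)=B(a,b)^{-1}\int_0^vu^{a-1}(1-u)^{b-1}du$. Differentiation in $v$ shows that
$$a\bigl(I_v(a,b)-I_v(a+1,b)\bigr)=b\bigl(I_v(a,b+1)-I_v(a,b)\bigr)=\frac{v^a(1-v)^b}{B(a,b)}.$$
This gives the first two recurrences when the real parts are positive, and \eqref{swap} gives the other two. Their right sides are holomorphic on $\Omega$, so they continue $V$ to $\Omega$.

Let $\a_1\to0+$ with the other parameters positive and fixed. The first beta variable tends to $0$, so $V\to1$. By the identity theorem, $V=1$ on the connected set $\Omega\cap\{\a_1=0\}$. Since $R=0$ for $\a_1\in\Z_{\le0}$, the first recurrence gives $V=1$ for all such $\a_1$. The assertion for $\a_2$ follows from \eqref{swap}.
\end{proof}

We call $A=(p_1,q_1,p_2,q_2)\in\Z_{>0}^4$ \emph{regular} if none of its four sums is divisible by $p_1$ or $p_2$, or is equal to $q_1$ or $q_2$.

\begin{lemma}\label{nonsum}
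If $A$ is regular and $f\in\Q(z)$, then $V(zA)-f(z)R(zA)$ does not have period $1$.
\end{lemma}

\begin{proof}
Suppose that it does. The periodicity persists on the connected domain $\{z\mid zA\in\Omega\}$, which contains $1/p_1+\Z$ and $1/p_2+\Z$. By Lemma \ref{contig}, for large $n$ the function equals $1$ at $1/p_1-n$ and $0$ at $1/p_2-n$. It therefore equals $1$ at $1/p_1+n$ and $0$ at $1/p_2+n$. At these points $0<V<1$ and $R>0$. Hence $f(1/p_1+n)<0<f(1/p_2+n)$ for all large $n$, which is impossible for a rational function.
\end{proof}

\subsection{Denominators}

\begin{lemma}\label{denom}
Let $X\ge3$.
\begin{enumerate}
\item If $b>0$ is rational with denominator $N\le X$, then the sequences $(b)_n/n!$, $n!/(b)_n$ and $1/(b+n)$ have type $4\log X$.
\item Let $\a\in\Q_{>0}^4$ have a common denominator at most $X$. The rational numbers
$$\frac{R(\a+\mathbf n)}{R(\a)},\quad\frac{V(\a+\mathbf n)-V(\a)}{R(\a)}\qquad(\mathbf n\in\Z_{\ge0}^4,\ |\mathbf n|\le n)$$
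have size and common denominator $O_\a(X^{cn})$, where $c$ is absolute.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $d_n=\operatorname{lcm}(1,\dots,n)=O(3^n)$. Recall that $\binom li$ divides $d_n$ for $i\le l\le n$.

(i) The three sequences grow at most polynomially, and $N^{2n}(b)_n/n!\in\Z$. The integer $\Delta_n=N^{2n+2}d_n(b)_{n+1}/n!$ is $O(X^{4n})$. The identities
$$\frac{(b)_{n+1}}{n!\,(b+i)}=\frac{(b)_i}{i!}\frac{(b+i+1)_{n-i}}{(n-i)!}\binom ni^{-1},\qquad
\frac{l!}{(b)_l}=l\sum_{i<l}\binom{l-1}i\frac{(-1)^i}{b+i}$$
show that $\Delta_n$ clears the denominators of $1/(b+i)$ for $0\le i\le n$, and of $l!/(b)_l$ for $1\le l\le n$.

(ii) The first number is a quotient of products of nine Pochhammer symbols in all. Write each as $l!\cdot((b)_l/l!)$. For $\mathbf n=(n_1,\dots,n_4)$, the factorials combine to
$$\binom{n_1+n_2}{n_1}\binom{n_3+n_4}{n_3}\binom{|\mathbf n|}{n_1+n_3}^{-1},$$
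so the assertion follows from (i). By Lemma \ref{contig}, the second number is a sum of at most $n$ terms. Each term is a number of the first kind times $\pm1/(b+i)$, where $b$ is a coordinate of $\a$ and $i\le n$. So (i) applies again.
\end{proof}

\subsection{Cyclotomic values}
The \emph{entries} of $A\in\Z_{>0}^4$ are its four coordinates, its four sums, and $|A|$. For $x\in(0,1]$ rational with exact denominator $N$, we say that $A$ \emph{splits} at $x$ if
$$V(xA)\in\Q(\mu_N)+\Q R(xA).$$
Suppose that the fractional parts of the coordinates of $xA$ are non-zero, and that the value of $V$ at these fractional parts lies in $\Q(\mu_N)$. Then $A$ splits at $x$, by Lemma \ref{contig}.

\begin{proposition}\label{count}
For every $\e>0$ there is a constant $c_\e$ with the following property. Let $\sS$ be a set of regular quadruples whose entries all lie in a set of at most $t$ integers, each at most $P$. Then the number of rational $x\in(0,1]$ with denominator at most $X$ at which at least $c_\e t$ elements of $\sS$ split is $O_{t,\e}(PX^{1+\e})$.
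\end{proposition}

\begin{proof}
Put $m=(2+\lceil9/\e\rceil)t$ and $c_\e=24m/t$. Then $(2t+1)/(m-2t)\le\e/3$. Take for the $\theta$'s the functions $\Gamma(jz)$, where $j$ runs through $t$ distinct positive integers including all the entries. Their shift ratios are $r_j=(jz)_j$. Let $w\ne0$, and let $j$ be the largest index occurring in $r^w$. The orders of $r^w$ at the points of $-1/j+\Z$ have non-zero sum, while for $f(z+1)/f(z)$ this sum is zero. So Assumption \ref{ass} (i) holds.

For $A\in\sS$, we have $R(zA)=\theta^{w(A)}$ with $w(A)\in\{-4,\dots,4\}^t$. By regularity, no gamma factor cancels. Hence $w(A)$ determines the coordinates of $A$ up to order, and any $24m$ elements of $\sS$ include $m$ with distinct weights. Since $|\sS|\le t^4$, it suffices to fix $A_1,\dots,A_m$ with distinct weights and to count the $x$ at which they all split.

Put $V_i(z)=V(zA_i)$. Lemma \ref{contig} gives the difference equations, and Lemma \ref{nonsum} gives Assumption \ref{ass} (ii). On $\operatorname{Re}z\ge1$, the integral in \eqref{defV} and the beta function in the numerator of $R$ are bounded by $1$. By Stirling's formula, $1/B(pz,qz)=O(e^{(p+q)|z|})$ there. So $V_i$ and $R_i$ are $O(e^{P|z|})$. By Lemma \ref{denom} (ii), we may take $\tau=O(mP\log X)$. Theorem \ref{dioph} with $d=X$ now gives the bound $O_{t,\e}\bigl(PX\log X\,(X^2\log X)^{\e/3}\bigr)$.
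\end{proof}

\section{Proofs of the main theorems}

In this section, we choose large families of parameters with few gamma factors. We use the standard estimates $\varphi(N)\gg N^{1-\e}$ and $2^{\omega(N)}\ll N^\e$, where $\omega(N)$ is the number of prime factors. We also use that an interval of length $\ell$ contains $\ell\varphi(N)+O(2^{\omega(N)})$ reduced fractions $h/N$.

\subsection{Fermat curves and their quotients}
We prove Theorem \ref{main}. Let $a>b\ge1$ be coprime. The curve $C_N^{a,b}$ is the quotient of $F_N$ by the kernel of $(\zeta,\zeta')\mapsto\zeta^a\zeta'^b$, and this kernel fixes all the forms $\o^{ua,ub}$. We let $C_N$ denote either $C_N^{a,b}$ or $F_N$, taking $(a,b)=(2,1)$ in the second case. By Lemma \ref{reduction}, for (i) and (ii) it suffices to count the $N$ for which $\nu_1(C_N)$ is torsion.

Let $H>32$ be an integer, and let $U$ be the set of primes in $(H,2H]$. If $a\le4H$, remove from $U$ the divisors of $b(a+b)$; there are at most two of them. For distinct $u,u'\in U$, put
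$$A_{u,u'}=(ua,ub,u'a,u'b).$$

These quadruples are regular. Indeed, $ua$ divides neither $u(a+b)$ nor $(u+u')a$. If it divides $u'(a+b)$, then $a\mid u'$ and $u\mid a+b$. If it divides $(u+u')b$, then $a\mid u+u'$ and $u\mid b$. In both cases $a\le4H$ and $u\mid b(a+b)$, which we have excluded. Moreover, $ub$ is smaller than all four sums. The same holds with $u$ and $u'$ exchanged.

The entries have the form $ja$, $jb$ or $j(a+b)$ with $j\le4H$. So Proposition \ref{count} applies with $t=12H$ and $P=8Ha$. Since $|U|\gg H/\log H$, we can fix $H$, depending only on $\e$, such that
\begin{equation}\label{pairs}
\tfrac12|U|\bigl(\tfrac12|U|-1\bigr)\ge12Hc_\e .
\end{equation}

We next check the hypothesis of Proposition \ref{criterion} for the pairs $u(a,b)$, $u'(a,b)$ and $-(u+u')(a,b)$. They lie in $\bI$ if $N>P$. Let $A=A_{u,u'}$, and let $S$ be the largest of its four sums. If $1/|A|<h_0/N<1/S$, then multiplication by $h_0$ moves all three pairs into $\bI_\holo$. This interval has length at least $b/P^2$. So it contains a reduced fraction $h_0/N$ unless $\varphi(N)2^{-\omega(N)}\ll P^2/b$. After discarding $O(a^2b^{-1}X^\e)$ integers $N\le X$, the hypothesis therefore holds for all $u\ne u'$.

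Let $N$ be a remaining integer for which $\nu_1(C_N)$ is torsion. Consider the units $h$ such that $hu(a,b)\in\bI_\holo$ for at least half of the $u\in U$. At least one of $h$ and $-h$ has this property, so there are at least $\varphi(N)/2$ of them. For each, Proposition \ref{criterion} and \eqref{pairs} show that at least $c_\e t$ of the $A_{u,u'}$ split at $\langle h\rangle/N$. By Proposition \ref{count}, the sum of $\varphi(N)$ over such $N\le X'$ is $O(aX'^{1+\e})$ for every $X'\le X$. Hence $O(aX'^{2\e})$ of them lie in $(X'/2,X']$. Summing over dyadic intervals and renaming $\e$ proves (i) and (ii).

For (iii), the pigeonhole principle gives a non-zero multiple of $(1,s)$ modulo $p$ which is represented by integers $(a',b')$ of absolute value at most $\sqrt p$. We may take them coprime. The curve is unchanged when we permute the triple $(a',b',-a'-b')$ or multiply it by a unit modulo $p$. Thus $C_p^{1,s}\simeq C_p^{a,b}$ with coprime $1\le b\le a\le2\sqrt X$, and each $(p,a,b)$ arises from at most six values of $s$. The case $a=b=1$ contributes $O(X)$ pairs. By (ii), the other cases contribute
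$$\ll X^\e\sum_{b<a\le2\sqrt X}a^2/b\ll X^{3/2+2\e}$$
exceptions. This completes the proof of Theorem \ref{main}. \qed

\subsection{Otsubo's values}
We prove Theorem \ref{values} (i). The number in the statement is $V(y,1-2y,1-2y,y)$ with $y=h/N$, by \cite[\S5.3]{otsubo}. For $\operatorname{Re}z>-1/2$, put
$$G(z)=\frac{\Gamma(1+z)^2}{\Gamma(1+2z)},\qquad
U(z)=\frac{G(z)^2}{\pi^2}\int_0^1\!\!\int_0^1\Bigl(\frac{u^2v^2(1-u)(1-v)}{(1-uv)^2}\Bigr)^z\frac{du\,dv}{1-uv}.$$
The function $U$ is holomorphic there. For $\operatorname{Re}z\ge0$, the double integral is bounded by its value $\pi^2/6$ at $z=0$.

For rational $z\in(-1/2,0)$, \cite[Proposition 5.3]{otsubo} gives
$$V(1+2z,-z,-z,1+2z)=\frac{\Gamma(1+z)^4}{\Gamma(-z)^2\Gamma(2+3z)^2}\F{1+2z}{1+2z}{1+2z}{2+3z}{2+3z}.$$
Expanding $(1-uv)^{-1-2z}$ and using the reflection formula, we obtain
\begin{equation}\label{UV}
V(1+2z,-z,-z,1+2z)=\sin^2(\pi z)\,U(z).
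\end{equation}
By analytic continuation, this holds for $\operatorname{Re}z>-1/2$. In view of \eqref{swap}, the number in the statement lies in $\Q(\mu_N)$ if and only if $U(-h/N)$ does.

On the line in \eqref{UV}, we have $R=\sin^2(\pi z)\pi^{-2}G(z)^3/(1+2z)$, and none of the nine gamma arguments is constant. So Lemma \ref{contig} gives
\begin{equation}\label{Urec}
U(z+1)-U(z)=\rho(z)\pi^{-2}G(z)^3,
\end{equation}
where $\rho\in\Q(z)$ has only rational poles. These poles are at most $-1/2$, since $U$ is holomorphic and $G$ does not vanish.

This family has only one parameter, so we reduce the number of gamma factors by means of the multiplication formula. The powers of $\pi$ in that formula require a choice of signs. Let $Q$ be an odd squarefree integer with $\sum_{q\mid Q}q\ge68Q$. For each prime $p\mid Q$, choose $\chi_p\colon\Z/p\Z\to\{\pm1\}$ with sum $1$, and put $\chi=\prod_p\chi_p$ on $\Z/Q\Z$. For $q\mid Q$, the sum of $\chi$ over any class $c$ modulo $q$ is $\pm1$. There are at least $34Q$ pairs $(q,c)$ with $q\mid Q$ and $0\le c<q/2$. Replacing $\chi$ by $-\chi$ if necessary, we can select $m=17Q$ of them for which this sum is $1$.

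Put $\gamma(y)=\Gamma(y+\frac12)/\Gamma(y)$ and $t=Q$, and define
$$\theta_l(z)=\pi^{-\chi(l)/2}\,64^{-z}\,\gamma(z+l/Q)^3\qquad(0\le l<Q).$$
The shift ratio of $\theta_l$ has its only pole at $-l/Q$ and its only zero at $-l/Q-1/2$. Since $Q$ is odd, these $2Q$ points are distinct modulo $\Z$. So Assumption \ref{ass} (i) holds.

For a selected pair $i=(q,c)$, put
$$j=Q/q,\qquad y_i=jz+c/q,\qquad R_i=\prod_{l\equiv c\ (q)}\theta_l .$$
The weights of the $R_i$ are distinct. The duplication and multiplication formulas give, for odd $j$,
$$\pi^{-2}G(y-\tfrac12)^3=8\pi^{-1/2}64^{-y}\gamma(y)^3,\qquad
\prod_{l=0}^{j-1}\gamma\bigl(y+\tfrac lj\bigr)=j^{-j/2}\bigl(jy+\tfrac12\bigr)_{(j-1)/2}\,\gamma(jy).$$
By our choice of signs, it follows that $\pi^{-2}G(y_i-\frac12)^3\in\lambda_i\,\Q(z)^*R_i$ for a non-zero algebraic number $\lambda_i$. Put $V_i(z)=\lambda_i^{-1}U(y_i-\frac12)$. By \eqref{Urec}, it satisfies a difference equation as in \S3, and $\rho_i$ has only rational poles.

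Suppose that $V_i-fR_i$ has period $1$. Both terms tend to $0$ along the positive real axis, so $V_i=fR_i$. Then $\pi^2U(n)\in\Q$ for large integers $n$. By \eqref{Urec}, it follows that $\pi^2U(0)=\pi^2/6$ is rational, which is false. So Assumption \ref{ass} (ii) holds. By Stirling's formula and Lemma \ref{denom} (i), the growth condition and condition (b) of Theorem \ref{dioph} hold with $\tau=O_Q(\log X)$.

Let $n\in(X/2,X]$ be prime to $2Q$. Suppose that the condition in Theorem \ref{values} (i) fails for every $N=2nq'$ with $q'\mid Q$. Take a reduced fraction $z=h/n$ in $(0,1/(2Q))$. Then each $\frac12-y_i$ lies in $(0,\frac12)$, and its exact denominator has the form $2nq'$. Hence all the $V_i(h/n)$ lie in the field generated by $\mu_{2nQ}$ and the $\lambda_i$, whose degree is $O_Q(X)$.

As $(2t+1)/(m-2t)\le1/5$, Theorem \ref{dioph} shows that there are $O(X^{3/2})$ such fractions in all. For large $X$, each $n$ contributes $\gg X^{3/4}$ of them, so there are $O(X^{3/4})$ such $n$. Each of the other $\gg X$ values of $n$ gives an integer $N=2nq'\le2QX$ satisfying the condition, and $N$ determines $n$. This proves Theorem \ref{values} (i). \qed

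\subsection{Almost all values}
We prove Theorem \ref{values} (ii). We may assume $\e<1/4$ and restrict to primes $N\in(X/2,X]$ with $X$ large. Put $P=\lceil X^{3/4+\e}\rceil$.

\begin{lemma}\label{equi}
Choose $h\in\FF_N^*$ and $A\in\{1,\dots,P\}^4$ uniformly and independently. As $X\to\infty$, the distribution of $hA\in\FF_N^4$ is within $o(1)$ of the uniform distribution in total variation.
\end{lemma}

\begin{proof}
For $\lambda\in\FF_N^*$, let $n_\lambda$ be the number of points in $\{1,\dots,P\}^2$ of the lattice $\{(u,u')\mid u'\equiv\lambda u\bmod N\}$. Let $m_\lambda\ll\sqrt N$ be the length of a shortest non-zero vector of this lattice. Then $n_\lambda=P^2/N+O(1+P/m_\lambda)$. A non-zero integer vector of length less than $N$ lies in at most one of these lattices, so $\sum_\lambda m_\lambda^{-4}=O(1)$. By Minkowski's inequality,
$$\Bigl(\sum_\lambda n_\lambda^4\Bigr)^{1/4}\le P^2N^{-3/4}+O(N^{1/4}+P)=(1+o(1))P^2N^{-3/4}.$$
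Two independent copies of $hA$ therefore coincide with probability
$$\frac{\sum_\lambda n_\lambda^4}{(N-1)P^8}\le(1+o(1))N^{-4}.$$
The lemma follows from the Cauchy-Schwarz inequality.
\end{proof}

Regard $A$ as the matrix with rows $(p_1,q_1)$ and $(p_2,q_2)$. Let $\sG$ be the set of non-singular $2\times2$ matrices with coefficients in $\{1,\dots,H\}$, where $H\ge2$ is fixed with $\eta H^4/4\ge12H^2c_\e$. Then $|\sG|\ge H^4/2$. For a given $A$, the entries (in the sense of \S4.3) of all the $gA$ with $g\in\sG$ lie in a set of at most $12H^2$ integers, each at most $8HP$.

The cube $\{1,\dots,M\}^4$ contains $O(M^3\log M)$ quadruples which are not regular. So all but $o(P^4)$ of the $A\in\{1,\dots,P\}^4$ are non-singular and have all the $gA$ regular. Call these $A$ good. For good $A$, the $gA$ are distinct.

Let $\sB\subset\FF_N^4$ be the set of numerators of the points $\a$ in the statement with $V(\a)\in\Q(\mu_N)$. Suppose that $|\sB|\ge\eta(N-1)^4$. Each $g\in\sG$ is invertible modulo $N$. By Lemma \ref{equi}, we have $hgA\in\sB$ with probability at least $\eta-o(1)$, and in that case $gA$ splits at $\langle h\rangle/N$. Averaging over $g$, we find at least $\frac\eta3(N-1)P^4$ pairs $(h,A)$ such that $A$ is good and at least $\frac\eta2|\sG|$ of the $gA$ split at $\langle h\rangle/N$.

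By Proposition \ref{count}, each good $A$ occurs in this way for $O(PX^{1+\e})$ fractions $\langle h\rangle/N$, counted over all $N\le X$. The number of exceptional primes in $(X/2,X]$ is therefore $O(PX^\e)=O(X^{3/4+2\e})$. Summing over dyadic intervals and renaming $\e$ completes the proof. \qed

\end{document}
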